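\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\vol}{\operatorname{vol}}

\title[Manifolds of positive spherical rank]{Rigidity of manifolds of positive spherical rank with a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a conjecture of Schmidt, Shankar and Spatzier: a complete Riemannian manifold with sectional curvature at least one and positive spherical rank is locally a compact rank one symmetric space. As a consequence, a metric on a complex, quaternionic or Cayley projective space of projective dimension at least two is symmetric if its curvature is at least one and its geodesic flow has least period $\pi.$
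\end{abstract}

\maketitle

\section{Introduction}

Let a compact rank one symmetric space be scaled so that its least sectional curvature is $1.$ Along each unit-speed geodesic $\gamma$ there is then a parallel unit normal field $E$ with $K(\gamma',E)\equiv 1,$ and $\sin t\,E(t)$ solves the Jacobi equation. A complete Riemannian manifold with $K\geq 1,$ or with $K\leq 1,$ has {\em positive spherical rank} if each of its geodesics carries such a field.

The analogous notions for $K\leq 0$ and $K\leq -1$ lead to the rigidity theorems of Ballmann \cite{Ba}, Burns and Spatzier \cite{BS} and Hamenst\"adt \cite{Ha}. For $K\leq 1,$ Shankar, Spatzier and Wilking \cite{SSW} proved that positive spherical rank implies local symmetry. Lower curvature bounds behave differently. For $K\geq 0$ rank rigidity fails \cite{SS}, and for $K\geq 1$ the field $\sin t\,E(t)$ need not detect the first conjugate point. Schmidt, Shankar and Spatzier state in \cite{SSS} the following conjecture:

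{\em A complete Riemannian manifold with $K\geq 1$ and positive spherical rank is locally isometric to a symmetric space of positive curvature.}

They study $n$-manifolds with at least $n-2$ independent fields $E$ along every geodesic. Within this class they prove the conjecture for odd $n,$ for spheres of dimension $n\neq 6,$ for K\"ahler metrics and under the Raki\'c duality principle. In particular it holds for $n=3.$ We prove it in general.

\begin{theorem}\label{main}
Let $M$ be a complete connected Riemannian manifold with $K\geq 1$ and positive spherical rank. Then its universal covering is isometric to one of the following spaces:
\begin{enumerate}
\item[{\rm (i)}] the unit sphere $S^n;$
\item[{\rm (ii)}] $\C P^d$ or ${\mathbb H}P^d,$ $d\geq 2,$ or $\C aP^2,$ with the symmetric metric of curvature $1\leq K\leq 4.$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
A metric on $\C P^d$ or ${\mathbb H}P^d,$ $d\geq 2,$ or on $\C aP^2,$ with $K\geq 1$ and whose geodesic flow is periodic of least period $\pi,$ is symmetric.
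\end{corollary}

The theorem is false for orbifolds, as weighted complex projective spaces show, so its proof has to use topology. In Sections 2 and 3 we show that all geodesics are closed with the same length, and in Section 4 we bound the volume from below. In Section 5 we construct totally geodesic projective planes and describe their Jacobi fields by a holomorphic bundle. In Section 6 this allows us to solve the Jacobi equation and to obtain the opposite bound for the volume.

The plan of passing from closed geodesics to the volume follows Wilking's work on Hopf fibrations \cite{Wi}. Section 2 is related to Warner's description of the fibres of the exponential map \cite{Wa}. Section 3 builds on Radeschi and Wilking \cite{RW}; reversal and half rotation of loops are also used in \cite{OAI} and \cite{CDZ} to compare a sublevel of the energy with its double. Section 4 uses Weinstein's method \cite{We}, applied to Blaschke manifolds by Reznikov and by Yang \cite{Ya}. The twistor construction of Section 5 is adapted from LeBrun and Mason \cite{LM} and Mason \cite{Ma}.

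\section{Periodicity of the geodesic flow}

From now on $M$ is compact and simply connected, of dimension $n\geq 4.$ We denote by $SM$ and $PM$ the unit and the projectivized tangent bundle, by $\phi_t$ the geodesic flow and by $\gamma_v$ the geodesic with initial velocity $v.$ Put
\[
W(X,Y)Z=R(X,Y)Z-\langle Y,Z\rangle X+\langle X,Z\rangle Y,\qquad W_v=W(\cdot,v)v .
\]
The Jacobi equation for normal fields is $\cJ Y:=Y''+Y+W_{\gamma'}Y=0,$ and $K\geq 1$ means $W_v\geq 0.$ For $v\in SM$ let $P_v\subset v^\perp$ consist of the vectors whose parallel extension along $\gamma_v$ always lies in the kernel of $W_{\gamma_v'}.$ Let $Q_v$ be its orthogonal complement in $v^\perp.$ Positive spherical rank means that $P_v\neq 0$ for all $v.$

\begin{proposition}\label{periodic}
If $P_v\neq 0$ for all $v,$ then $\phi_{2\pi}$ is the identity.
\end{proposition}

\begin{proof}
Define $g:SM\to M^3$ by $g(v)=(\gamma_v(0),\gamma_v(\pi),\gamma_v(-\pi)).$ Let $K^{\pm}_v$ be the space of values $J'(0)$ of the Jacobi fields vanishing at $0$ and $\pm\pi.$ Then $\ker dg_v=K_v^+\cap K_v^-\supset P_v.$ Suppose that the open set $O=\{v\mid\gamma_v(\pi)\neq\gamma_v(-\pi)\}$ is not empty. Let $O_1\subset O$ be the open subset on which the rank of $dg$ takes its greatest value $\mu$ in $O.$

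By the constancy of the Wronskian, a vector $\xi$ lies in $K_v^+\oplus\R v$ if and only if some triple $(\xi,\xi_+,0)$ is orthogonal to the image of $dg_v.$ The same holds for $K_v^-$ and triples $(\xi,0,\xi_-).$ In $O_1$ this image is locally constant along the fibres of $g,$ hence so is $\ker dg_v\oplus\R v.$ The components of the fibres of $g|_{O_1}$ are therefore open subsets of great spheres of positive dimension.

By \cite[3.4.3]{Fe}, the set of points of rank less than $\mu$ has an image of zero $\mu$-dimensional Hausdorff measure. Since $O$ is a union of fibres, some non-empty fibre lies entirely in $O_1.$ Being compact, it contains a whole great sphere, and so a pair $\pm v.$ But $g(v)=g(-v)$ contradicts $v\in O.$ Thus $\gamma(t+\pi)=\gamma(t-\pi)$ for every geodesic and every $t.$
\end{proof}

Suppose that the geodesic flow is periodic, with least period $T.$ We call $M$ a {\em Zoll manifold} if all prime closed geodesics have length $T;$ they are not required to be simple. Let $\Lambda$ be the space of $H^1$ loops $\R/\Z\to M,$ which contains $M$ as the set of constant loops. We shall use the following known results.
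\begin{enumerate}
\item[(A)] (Bott, Samelson, McCleary; \cite[7.37]{Be}, \cite{Mc}.) $H^*(M;\Z)=\Z[y]/(y^{d+1}),$ where $\deg y=a$ and $n=ad.$ Either $d=1,$ or $a\in\{2,4\},$ or $(a,d)=(8,2).$
\item[(B)] (\cite{RW}.) The energy on $\Lambda$ is a Morse--Bott function, perfect for the rational $S^1$-equivariant cohomology of $(\Lambda,M).$ If $M$ is spin, its negative bundles are orientable.
\item[(C)] (\cite{RW}.) If $d=1,$ so that $M$ is a topological sphere, then $M$ is Zoll.
\end{enumerate}
The number $I$ of conjugate points in $]0,T],$ counted with multiplicity, is the same on all geodesics. Since all Jacobi fields are periodic, a closed geodesic of length $kT$ has index $kI-n+1,$ both as a based and as a free loop. On a Zoll manifold the first critical manifold carries the lowest homology of $(\Lambda,M),$ which lies in degree $a-1.$ So {\em each geodesic of a Zoll manifold has $a-1$ conjugate points in $]0,T[.$}

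\section{The length of the closed geodesics}

No curvature assumption is made in this section or in the next.

\begin{proposition}\label{zoll}
If the geodesic flow is periodic and $d\geq 2,$ then $M$ is Zoll.
\end{proposition}

Coefficients are taken in $\Z_2$ until the end of the proof. Let $\Omega\subset\Lambda$ be the space of loops at a point $p.$ A superscript $L$ denotes the set where $(\int_0^1\|\gamma'\|^2)^{1/2}<L.$ Let $\rho$ be the reversal of loops, $\tau$ the rotation by a half period, $G=\langle\rho,\tau\rangle$ and $H_\rho^*({\rm pt})=\Z_2[w].$ Put
\[
N=n+a-2,\qquad u_i=iN-n+1 .
\]
The Eilenberg--Moore spectral sequence for the Pontryagin ring $H_*(\Omega)$ starts from the product of an exterior algebra on a class $x$ of degree $a-1$ and a polynomial algebra on a class $\sigma$ of degree $N.$ There is no room for a differential on either generator. So $\tilde H_*(\Omega)$ has the basis $x\sigma^{i-1},\sigma^i,$ $i\geq 1,$ in degrees $u_i$ and $iN.$ Fix a small $\varepsilon>0.$

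\begin{lemma}\label{levels}
$I=jN$ for an integer $j.$ If $(L,i)$ is $(T-\varepsilon,j)$ or $(kT+\varepsilon,kj+1),$ then:
\begin{enumerate}
\item[{\rm (i)}] $H_q(\Omega,\Omega^L)=0$ for $q<iN,$ $q\neq u_i,$ and it is $\Z_2$ for $q=u_i$ and for $q=iN,$ where it is generated by $\sigma^i;$
\item[{\rm (ii)}] $H_q(\Omega,\Omega^L)\to H_q(\Lambda,\Lambda^L)$ is an isomorphism for $q\leq u_i.$
\end{enumerate}
\end{lemma}

\begin{proof}
Counting conjugate points, the homology of $\Omega^T$ vanishes above degree $I-n+1,$ and that of $\Omega^{kT+\varepsilon}$ above degree $kI.$ The loops of length $T$ form a non-degenerate critical sphere $S^{n-1}$ of index $I-n+1.$ Its negative disc bundle can therefore be completed, below the level $T,$ to an $I$-cycle $S.$

Let $\Omega'$ be the space of paths from $p$ to a nearby point which is not conjugate to $p.$ Concatenation with $S,$ parametrized as in \cite{GH} so that levels add, raises the level in $\Omega'$ by $T.$ The geodesics in $\Omega'$ longer than $T$ are the extensions $\hat\gamma$ by one period of all the geodesics $\gamma\in\Omega',$ and ${\rm ind}\,\hat\gamma=I+{\rm ind}\,\gamma.$ If $D$ is the unstable disc of $\gamma,$ then $\hat\gamma$ is the only critical point at the top level of $S\cdot D.$ The tangent space of $S\cdot D$ at $\hat\gamma$ has dimension ${\rm ind}\,\hat\gamma$ and the Hessian is non-positive on it, so it is transverse to the stable manifold. Thus concatenation induces an isomorphism at each critical level. By the five lemma,
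\[
H_q(\Omega,\Omega^{kT+\varepsilon})\cong\tilde H_{q-kI}(\Omega).
\]
For large $q$ the left side is $H_q(\Omega).$ So the set $\{0,a-1\}\subset\Z/N$ is invariant under addition of $I,$ and since $2(a-1)<N,$ we get $I=jN.$ Now (i) follows from this isomorphism, the vanishing above and, for $L=T-\varepsilon,$ the contribution of $S^{n-1}$ in degrees $u_j$ and $jN.$

No geodesic loop in $M$ has length in $[L-\varepsilon/2,L+\varepsilon/2].$ Over a small ball we may thus join the base points by short segments and use the gradient flow with fixed base point, to see that $(\Lambda,\Lambda^L)$ has there the homology of any one fibre. The Leray spectral sequence of $\Lambda\to M$ gives (ii).
\end{proof}

\begin{lemma}\label{cycle}
The class $\sigma$ is represented by a closed $N$-manifold $Z_1$ with an involution, whose fixed set has positive codimension, and a $\rho$-equivariant map $Z_1\to\Omega.$
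\end{lemma}

\begin{proof}
The evaluation $\Omega\times[0,1]\to M$ is invariant under $(\gamma,t)\mapsto(\rho\gamma,1-t).$ By the Thom isomorphism, the pull-back of $y$ defines a class $\bar y\in\tilde H_\rho^{a-1}(\Omega)$ lifting the generator, and $w\bar y$ is the pull-back $y_*$ of $y$ by $\gamma\mapsto\gamma(1/2).$ Pull back the equivariant square of $y$ on $M\times M$ by the maps $\gamma\mapsto(\gamma(t),\gamma(1-t)).$ For $t=0$ we get zero, and for $t=1/2$ the total Steenrod square $y_*^2+w^ay_*.$ Hence
\[
w^{n+1}\bar y=w^{ad}y_*=y_*^{d+1}=0 .
\]
Suppose that the generator $\zeta$ of $H^N(\Omega)$ lifts to $\tilde H^*_\rho(\Omega).$ Then so does $\bar y\zeta,$ which is non-zero on $x\sigma.$ All classes of degree at most $N+1$ would lift, so $w$ would act injectively in these degrees, giving $w^{n+1}\bar y\neq 0.$

So $\zeta$ does not lift, and by the Gysin sequence $\sigma$ is the transfer of a class in $\tilde H_N^\rho(\Omega).$ By Thom's theorem this class is represented by a compact manifold with a free involution, mapped equivariantly to $\Omega,$ whose boundary goes to the constant loop. Identifying the boundary points by the involution gives $Z_1.$
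\end{proof}

Concatenation in equal times maps $Z_i=(Z_1)^i$ equivariantly to $\Omega,$ where $\rho$ also reverses the order of the factors. The map $Z_{2i}=Z_i\times Z_i\to\Lambda$ is $G$-equivariant, with $\tau$ exchanging the two factors. The fixed sets in $\Lambda$ of $\rho,$ $\tau\rho$ and $G$ are spaces of free paths, and retract onto $M.$ So a class $\beta\in H_\rho^{iN}(\Lambda,\Lambda^L)$ determines a class relative to the fixed set of $\rho,$ which can be integrated over $(Z_i\setminus Z_i^\rho)/\rho.$ We write $\langle\beta,Z_i\rangle$ for the result. Call $(L,i)$ {\em admissible} if $H^q(\Lambda,\Lambda^L)=0$ for $q<u_i$ and there is $\alpha\in H_\rho^{u_i}(\Lambda,\Lambda^L)$ with $\langle w^{n-1}\alpha,Z_i\rangle=1.$

\begin{lemma}\label{halving}
The pairs of Lemma {\rm \ref{levels}} are admissible. If $(L,2i)$ is admissible, so is $(L/2,i).$
\end{lemma}

\begin{proof}
For a pair of Lemma \ref{levels}, let $z\in H^\rho_{iN}(\Omega,\Omega^L)$ be the class of $Z_i.$ Its transfer $\sigma^i$ is non-zero and $1+\rho_*=0$ in this degree, so $z$ does not come from ordinary homology. By the Gysin sequence $w\cap z\neq 0,$ and the cap product with $w$ is injective in the degrees strictly between $u_i$ and $iN.$ So $w^{n-1}\cap z\neq 0,$ and Lemma \ref{levels} (ii) provides $\alpha.$

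Let $(L,2i)$ be admissible. The fixed set of $\tau$ in $(\Lambda,\Lambda^L)$ is $(\Lambda,\Lambda^{L/2}).$ Write $H_\tau^*({\rm pt})=\Z_2[t].$ If $0\neq\beta\in H^q(\Lambda,\Lambda^{L/2}),$ its equivariant square is a class on the submanifold $\{\gamma(0)=\gamma(1/2)\},$ relative to the part below $L.$ This submanifold has codimension $n,$ and the push-forward is a class in $H_\tau^{2q+n}(\Lambda,\Lambda^L).$ Its restriction to the fixed set has the leading term $t^{q+n}\beta\neq 0.$ Hence $2q+n\geq u_{2i}=2u_i+n-1,$ that is, $q\geq u_i.$

The class $\alpha$ for $(L,2i)$ has the lowest possible degree and $\tau$ is homotopic to the identity, so $\alpha$ lifts to $\tilde\alpha\in H_G^*(\Lambda,\Lambda^L).$ On the fixed set of $\tau,$
\[
\tilde\alpha=\sum_{q\geq u_i}\alpha_q\,t^{u_{2i}-q},\qquad\alpha_q\in H_\rho^q(\Lambda,\Lambda^{L/2}).
\]
Remove from $Z_{2i}$ the fixed sets of $\rho$ and $\tau\rho,$ and divide by $\rho.$ On the resulting manifold $\tilde\alpha$ gives a $\tau$-equivariant class with compact support. The fixed set of $\tau$ is $(Z_i\setminus Z_i^\rho)/\rho,$ and its normal Euler class has the leading term $t^{iN}.$ For reasons of degree only $q=u_i$ contributes to the localization formula, which gives $\langle w^{n-1}\alpha_{u_i},Z_i\rangle=\langle w^{n-1}\alpha,Z_{2i}\rangle=1.$
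\end{proof}

\begin{lemma}\label{index}
A closed geodesic $c$ of index at most $u_i$ has length $\ell\leq iT/j,$ and equality implies $\ell\in T\Z.$
\end{lemma}

\begin{proof}
Let $m\ell=kT.$ By Bott's formula \cite{Bo}, $kjN-n+1=\sum_{\omega^m=1}I(\omega),$ where $I(\omega)$ is the index on the normal fields with $X(t+\ell)=\omega X(t).$ The fields vanishing at a given point have codimension $n-1,$ so $I(\omega)\leq I(1)+n-1\leq iN.$ This gives $kj\leq mi.$

Suppose that some Jacobi field $J\neq 0$ has a multiplier $\omega\neq 1.$ Add $J$ to a maximal negative subspace, and choose the point where $J\neq 0.$ We get $I(\omega)\leq I(1)+n-2,$ so $kj<mi.$ In the case of equality all Jacobi fields are therefore $\ell$-periodic. Then $\phi_\ell$ has finite order and trivial differential at a fixed point, so it is the identity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zoll}]
If $(L,i)$ is admissible, there is a closed geodesic of index at most $u_i$ and length at least $L.$ The lengths form a discrete set. If $j$ were even, $((T-\varepsilon)/2,j/2)$ would be admissible. By Lemma \ref{index} the corresponding geodesic would have length $T/2,$ against the equality case of that lemma. So $j$ is odd, and $2^s=kj+1$ for arbitrarily large $s.$ Halving $s$ times, we obtain admissible pairs $(L,1)$ with $L>(1-2^{-s})T/j.$ Lemma \ref{index} now gives $j=1.$

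The closed geodesics of length $T$ thus have index $a-1.$ Suppose that there are shorter ones, and let $C$ be a critical manifold of least length. Its index is at most $a-1.$ Its negative bundle is orientable: for $a\geq 4$ by (B), and for $a=2$ because it is zero or is the restriction, by iteration, of the negative line bundle over the simply connected manifold $SM.$ By (B), $C$ and $SM$ give two independent classes of degree at most $a-1$ in $H^*_{S^1}(\Lambda,M;{\mathbb Q}).$ But there is only one.
\end{proof}

\section{The volume of a Zoll manifold}

Let $M$ be Zoll with $T=\pi.$ The flow and the reversal define a free action of $O(2)$ on $SM.$ Put $\cG=SM/S^1$ and ${\mathcal B}=SM/O(2).$ The map $\exp_p$ induces a map $\R P^n\to M,$ where $\R P^n$ is the ball of radius $\pi/2$ with antipodal boundary points identified.

\begin{lemma}\label{degree}
This map has odd degree.
\end{lemma}

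\begin{proof}
The preimages of a regular value $q$ correspond to the intersections of the homotopic immersions $P_pM\to{\mathcal B}$ and $P_qM\to{\mathcal B}.$ Their number modulo $2$ is the top Stiefel--Whitney number of the normal bundle of the first. This is the bundle $v^\perp$ over $\R P^{n-1},$ for which the number is $1.$
\end{proof}

\begin{proposition}\label{volume}
If $d\geq 2,$ then $\vol M\geq V_0:=\vol S^{n-1}\int_0^{\pi/2}\sin^{n-1}t\,\cos^{a-1}t\,dt.$
\end{proposition}

\begin{proof}
Let $e\in H^2(\cG;\Z)$ be the Euler class of $SM\to\cG.$ By \cite{We}, the ratio of $\vol M$ to the volume of the sphere of radius $1/2$ is $\frac12|e^{n-1}[\cG]|.$ The number $V_0$ is the volume of the symmetric space with the same $(a,d),$ for which this ratio is \cite[Ch.~2]{Be}
\begin{equation}\label{weinstein}
i_0=\binom{2d-1}{d-1},\qquad\frac{1}{2d+1}\binom{4d-1}{2d-1},\qquad 39\qquad\quad(a=2,4,8).
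\end{equation}

{\em Step 1: two relations.} The even cohomology of $SM$ is $\Z[y]/((d+1)y^d,y^{d+1}),$ and its odd cohomology starts in degree $n+a-1.$ By the Gysin sequence and Poincar\'e duality, $H^*(\cG;\Z)$ is torsion-free and equal to $\Z[e,x]/{\mathfrak a},$ where $x$ pulls back to $y.$ The ideal ${\mathfrak a}$ starts in degree $n,$ with one generator congruent to $(d+1)x^d$ modulo $e.$ Put $u=e^{a/2}.$

Let $V\to\cG$ be the negative bundle of the prime geodesics, of rank $a-1.$ Let ${\mathcal T}$ be the $S^a$-bundle of the sum of $V$ and the plane bundle of $SM\to\cG.$ The negative discs map equivariantly to $\Lambda,$ with their boundaries pushed down to $M.$ Evaluation gives a map ${\mathcal T}\to M$ extending the projection of $SM\subset{\mathcal T}.$ Each disc generates $H_{a-1}(\Lambda,M;\Z)\cong H_a(M;\Z),$ so $y$ restricts to a generator on the fibres, and
\[
H^*({\mathcal T})=H^*(\cG)[y]/(y^2-sy+m)
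\]
for some classes $s,m.$ The square of the Euler class of the vertical tangent bundle is the Pontryagin class $e^2p_{a/2-1}(V),$ which comes from $\cG.$ So this Euler class is $2y-s.$ It vanishes on $SM.$ Hence
\begin{equation}\label{sm}
s=2x+\lambda u,\qquad m=x^2+\mu xu+\mu'u^2,\qquad s^2-4m=e^2p_{a/2-1}(V)
\end{equation}
for integers $\lambda,\mu,\mu'.$ We may take the last equality to hold in $\Z[e,x].$ (For $d=2$ the two sides differ by $c$ times the relation $3x^2+\cdots,$ where $4\mid c,$ and we modify the representative of $m.$)

Define $h_0=1,$ $h_1=s$ and $h_{i+1}=sh_i-mh_{i-1}.$ Modulo $y^2-sy+m$ we have $y^{d+1}=h_dy-mh_{d-1}.$ Therefore $h_d$ and $mh_{d-1}$ belong to ${\mathfrak a}.$

{\em Step 2: the resultant $\lambda^2-2\lambda\mu+4\mu'$ of $s$ and $m$ is $\pm1.$} The classes $e,x$ give a map ${\mathcal T}\to{\mathcal P}=M\times\C P^\infty\times K(\Z,a),$ surjective in cohomology, with kernel $H^*({\mathcal P},{\mathcal T}).$ On $SM$ it factors through $M$ up to homotopy. We get a homomorphism $\theta$ from this kernel to $H^*(M,SM),$ linear over $e\mapsto 0,$ $x\mapsto y.$ Since $h_d$ restricts to the Euler class $(d+1)y^d$ of $M,$ the class $U=\theta(h_d)$ is the Thom class. As $H^{2a}(M,SM)$ injects into $H^{2a}(M),$ $\theta$ kills $y^2-sy+m.$ Thus $\theta(mh_{d-1})=yU.$

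Let $\ell$ be a prime. Since $H^*(\cG)$ is torsion-free, $\theta(h_d)=U$ shows that $h_d\not\equiv 0$ modulo $\ell.$ Suppose that $mh_{d-1}\equiv(\nu x+\nu'u)h_d.$ Applying $\theta$ gives $\nu\equiv 1,$ while the coefficients of $x^{d+1}$ give $d\equiv\nu(d+1).$ This is impossible. Now a Gorenstein ideal of codimension two has two generators. Those of ${\mathfrak a}$ modulo $\ell$ have degrees $n$ and $n+a,$ because $\dim\cG=2n-2.$ So $h_d$ and $mh_{d-1}$ generate it. Then $s$ and $m$ have no non-trivial common zero in characteristic $\ell,$ which proves the claim.

In particular $\lambda$ is odd, and changing $x$ we assume that $\lambda=1.$

{\em Step 3: if $a\geq 4,$ then $\mu$ is even.} We work modulo $2.$ From $\Sq^2y=0$ and $y^2=sy+m$ we get $0=\Sq^2m=\mu u\Sq^2x.$ The only possible relation in this degree, $eh_2,$ contains $ex^2.$ So it is enough to show that $\Sq^2x\neq 0.$

Let $w_1,w_2\in H^*({\mathcal B})$ be the classes of the $O(2)$-bundle. By the Serre spectral sequence they generate $H^*({\mathcal B})$ below degree $a,$ and satisfy at most one non-zero relation in degree $a+2.$ The circle bundle $PM\to{\mathcal B}$ has Euler class $w_2.$ By Lemma \ref{degree}, $y$ is non-zero on $\R P^n.$ So the integral of $y$ along the fibres of $PM\to{\mathcal B}$ is non-zero on $P_pM,$ and it has the form $w_1^{a-1}+w_1w_2b,$ with $\deg b=a-4.$ It is killed by $w_2.$ Thus
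\[
\kappa=w_2w_1^{a-2}+w_2^2b
\]
satisfies $w_1\kappa=0,$ and is the transfer of a class in $H^a(\cG).$ In $\Z_2[w_1,w_2],$
\[
\Sq^2\kappa\equiv w_1^2\kappa+w_2^2w_1^{a-2}\pmod{w_2^3}.
\]
This is neither $0$ nor $w_1^2\kappa,$ so $\Sq^2\kappa\neq 0$ on ${\mathcal B}.$ Since the transfer commutes with $\Sq^2$ and $\Sq^2u=0,$ we get $\Sq^2x\neq 0.$

The resultant is now $1$ modulo $4,$ hence equal to $1,$ and (\ref{sm}) gives
\begin{equation}\label{quadratic}
s^2-4m=\alpha su-u^2,\qquad\alpha=2(1-\mu)\equiv 2\pmod 4 .
\end{equation}
If $a=8,$ we also have $3\mid\alpha.$ Indeed, modulo $3$ the first Steenrod power kills $y,$ hence $s$ and $m,$ and (\ref{quadratic}) yields $\alpha se^6+e^{10}=0.$ This must be a multiple of the only relation in degree $20,$ which is $e^2h_2\equiv\alpha se^6-e^{10}.$ So $|\alpha|\geq 2$ for $a=4,$ and $|\alpha|\geq 6$ for $a=8.$

{\em Step 4.} Give $s,m$ the weights $1,2.$ The ring $\Z[s,m]/(h_d,h_{d+1})$ is that of the Grassmannian of planes in $\C^{d+1}.$ It vanishes above weight $2d-2,$ and in that weight a polynomial $B$ equals $\beta m^{d-1},$ where
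\[
\beta=\frac2\pi\int_0^\pi B(2\cos t,1)\sin^2t\,dt,
\]
by the orthogonality of the Chebyshev polynomials $h_i(2\cos t,1).$ For $a=2,$ (\ref{sm}) gives $e^{n-1}=Be$ with $B=(s^2-4m)^{d-1}.$ For $a\geq 4,$ reducing $u^{2d-1}$ by (\ref{quadratic}) gives $e^{n-1}=Be^{a-1}$ with
\[
B=\sum_i\binom{2d-2-i}{i}(\alpha s)^{2d-2-2i}(4m-s^2)^i .
\]
Here $\beta$ increases with $|\alpha|.$ For $\alpha=2$ we have $4B(s,1)=(s+2)^{2d-1}-(s-2)^{2d-1},$ and $\beta$ is half the $2d$-th Catalan number. For $d=2$ we have $\beta=\alpha^2+3.$ For $a=2$ we have $|\beta|=\frac12\binom{2d}{d}.$ Comparing with (\ref{weinstein}), $|\beta|\geq i_0$ in every case. Finally $m^{d-1}e^{a-1}[\cG]$ is non-zero, and it is even because $m^{d-1}u=-2xm^{d-1}.$ So $|e^{n-1}[\cG]|\geq 2i_0.$
\end{proof}

\section{Totally geodesic planes and their Jacobi fields}

In this section and the next, $M$ is Zoll with $T=\pi$ and $K\geq 1.$

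\begin{lemma}\label{planes}
The spaces $P_v$ are the kernels of a smooth bundle map of rank at most $a-1.$ For every unit vector $E\in P_v,$ the exponential map of ${\rm span}\{v,E\}$ defines a totally geodesic isometric immersion of the projective plane of curvature $1.$
\end{lemma}

\begin{proof}
The function $f(v,E)=\langle W_vE,E\rangle$ is non-negative on the compact manifold of orthonormal pairs. Hence $|df|\leq C\sqrt f,$ that is,
\begin{equation}\label{gradient}
W(E,v)v,\quad W(E,v)E,\quad\langle(\nabla W)(E,v)v,E\rangle\quad\mbox{are }O(\sqrt f\,).
\end{equation}
For any pair, extend $E$ by parallel translation along $\gamma=\gamma_v$ and put
\[
Y=\sin t\,E,\qquad F=\cJ Y=\sin t\,W_{\gamma'}E,\qquad\epsilon^2=\int_0^\pi\langle F,Y\rangle=\int_0^\pi f\sin^2t\,dt .
\]
Let $\Pi_v$ be the $L^2$-projection onto the positive eigenspaces of $\cJ,$ with Dirichlet conditions on $[0,\pi].$ The nullity is constant, so $\Pi_v$ is smooth in $v,$ has rank $a-1,$ and the positive eigenvalues stay away from zero. Expanding $Y$ in eigenfunctions, we see that $b(v,E)=\Pi_vF$ satisfies
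\begin{equation}\label{gap}
\epsilon\leq C\|b\|,\qquad\|b\|\leq\|F\|\leq C\epsilon .
\end{equation}
If $\epsilon=0,$ then $Y$ is a Jacobi field on $[0,\pi],$ so $E(\pi)=-E(0)$ and $E\in P_v.$ Thus $P_v=\ker b(v,\cdot).$

Now rotate the pair in its plane by an angle $s.$ The variation field $J$ of $\gamma$ satisfies $\cJ(J-Y)=-F$ with zero initial data, so $J=Y+O(\epsilon)$ in the $C^1$ norm. From $\nabla_t\nabla_sE=R(\gamma',J)E$ and (\ref{gradient}) we get $\nabla_sE=-\cos t\,\gamma'+O(\epsilon).$ Therefore
\[
\nabla_sF=\sin^2t\,(\nabla_EW)(E,\gamma')\gamma'+\sin t\cos t\,W(E,\gamma')E+O(\epsilon).
\]
Let $\psi$ be a field of norm one in the image of $\Pi_v.$ The second Bianchi identity gives
\[
\langle(\nabla_EW)(E,\gamma')\gamma',\psi\rangle=\langle(W(E,\gamma')E)',\psi\rangle+\langle(\nabla_\psi W)(E,\gamma')\gamma',E\rangle .
\]
Integrating by parts and using (\ref{gradient}), $\int\langle\nabla_sF,\psi\rangle=O(\epsilon).$ With (\ref{gap}) this yields $\|\nabla_sb\|\leq C\|b\|.$

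So if $E\in P_v,$ then $\epsilon=0$ for all $s.$ In that case $J=\sin t\,E$ and $\nabla_sE=-\cos t\,\gamma',$ and the surface is totally geodesic with metric $dt^2+\sin^2t\,ds^2.$ As its geodesics have period $\pi,$ it is an immersed projective plane.
\end{proof}

Assume from now on that the spherical rank is positive. Call $v$ {\em generic} if $\dim P$ is constant near $v.$ Generic vectors form an open, dense, flow-invariant set, on which $P$ is a smooth bundle.

Let $\Sigma=S^2/\pm$ be one of these planes and $\nu$ its normal bundle. Write $W_{u,u'}$ for the polarization of $u\mapsto W_u|_\nu,$ where $u\in T\Sigma.$ Let ${\mathbb P}$ be the complex projective plane of two-dimensional subspaces $c\subset\C^3,$ so that $\cO(1)$ has fibre $\Lambda^2c^*.$ Its real points are the geodesics of $\Sigma.$ A vector $z\in\C^3\setminus 0$ defines a section of $\cO(1),$ vanishing on the line $l_z=\{c\mid z\in c\}.$

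Let $\varphi$ be a $\nu$-valued one-form on $\Sigma,$ possibly zero, such that $\cJ Y=\varphi(\gamma')$ has a $\pi$-periodic solution along every geodesic of $\Sigma.$

\begin{lemma}\label{twistor}
There is an exact sequence $0\to\cN\to\tilde\cN\to\cO(1)\to 0$ of holomorphic bundles on ${\mathbb P},$ compatible with conjugation and with $\cN$ independent of $\varphi,$ such that:
\begin{enumerate}
\item[{\rm (i)}] for real $c,$ $\tilde\cN_c$ is the space of pairs $(Y,\sigma),$ where $\sigma\in\C$ and $Y$ is a $\nu\otimes\C$-valued solution of $\cJ Y=\sigma\varphi(\gamma')$ along $c,$ and $\cN_c$ is the subspace $\sigma=0;$
\item[{\rm (ii)}] for real $x,$ $\tilde\cN|_{l_x}\cong\cO(1)^{n-1}\oplus\cO^{n-2}$ and $\cN|_{l_x}\cong\cO(1)^{n-2}\oplus\cO^{n-2},$ and at real points the first summands consist of the solutions vanishing at $x;$
\item[{\rm (iii)}] the Wronskian extends to a non-degenerate pairing $\cN\otimes\cN\to\cO(1);$
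\item[{\rm (iv)}] a section $\xi$ of $\nu$ which is a Jacobi field along every geodesic of $\Sigma$ extends to a holomorphic section of $\cN.$
\end{enumerate}
\end{lemma}

\begin{proof}
Let ${\mathcal Z}=\{(\pm x,c)\in\Sigma\times{\mathbb P}\mid x\in c\}.$ The projection $q:{\mathcal Z}\to{\mathbb P}$ is the real blow-up along the real locus. Its exceptional set ${\mathcal Z}_\R$ is the projectivized tangent bundle of $\Sigma,$ fibred by the lifted geodesics. Locally write $c={\rm span}\{x,u\},$ with $u=e_1+\lambda e_2$ for a frame of $T\Sigma.$ The geodesic spray $\Xi=u+\Gamma(x,\lambda)\partial_\lambda$ is polynomial in $\lambda,$ so it is defined for complex $\lambda.$ The commuting fields $\Xi$ and $\partial_{\bar\lambda}$ kill the holomorphic functions of $c,$ and span $T^{0,1}{\mathbb P}$ off ${\mathcal Z}_\R.$

Consider on ${\mathcal Z}$ the bundle of pairs $(\Phi,\sigma)\in{\rm Hom}(c,\nu_x\otimes\C)\oplus\Lambda^2c^*,$ where $(x,\Phi,\sigma)$ is identified with $(-x,-\Phi,\sigma).$ It is holomorphic along the lines $l_x.$ Define a derivation $D$ in the direction $\Xi$ by $D\sigma=\Xi\sigma$ and
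\[
(D\Phi)(z)=\nabla_\Xi(\Phi(z))+W_{u,z^\top}\Phi(x)-\sigma(x,u)\varphi(z^\top),
\]
where $z\in c$ depends holomorphically on $c$ and $z^\top$ is its component orthogonal to $x.$ The coefficients are holomorphic in $\lambda,$ so $D$ commutes with $\partial_{\bar\lambda}.$ This gives a holomorphic structure off ${\mathcal Z}_\R.$ Along a lifted geodesic, a section is killed by $D$ exactly when $\sigma$ is constant and $Y=\Phi(x)$ satisfies $Y'=\Phi(x')$ and $\cJ Y=\sigma(x,x')\varphi(x').$ All these solutions are periodic, and they form a smooth bundle on the real locus.

Take a local frame ${\bf s}$ of this bundle, and extend it from ${\mathcal Z}_\R$ so that $\partial_{\bar\lambda}{\bf s}$ is flat (vanishes to infinite order) along ${\mathcal Z}_\R.$ Then $D{\bf s}$ vanishes on ${\mathcal Z}_\R$ and $\partial_{\bar\lambda}D{\bf s}$ is flat, so $D{\bf s}$ is flat. Since the derivatives of $q^{-1}$ grow at most polynomially, the matrix of $\bar\partial$ in this frame descends to a smooth form on ${\mathbb P}.$ The transition matrix between two such frames differs by a flat matrix from the pull-back of an almost analytic extension, so it descends too. We obtain a smooth bundle $\tilde\cN$ on ${\mathbb P}$ with an integrable operator $\bar\partial,$ hence a holomorphic bundle. Let $\cN=\{\sigma=0\}.$ This proves (i).

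On $l_x$ the bundle $c^*$ is $\cO(1)\oplus\cO,$ the first summand being the annihilator of $x.$ This gives (ii). For (iii) use the form $\langle\Phi z,\Psi z'\rangle-\langle\Phi z',\Psi z\rangle,$ and for (iv) put $\Phi(z)=\langle z,x\rangle\xi+\nabla_{z^\top}\xi.$ Both are killed by $D$ for real $\lambda,$ hence for all $\lambda.$ They are continuous on ${\mathbb P}$ and holomorphic off the real locus, so they are holomorphic.
\end{proof}

Let $v$ be generic, let $\Sigma$ be the plane of $(v,E),$ and let $c\in{\mathbb P}$ be the geodesic $\gamma_v.$ The lines through $c$ are the $l_z$ with $z$ in the projective line $P(c),$ whose real points are the points of $\gamma_v.$

\begin{lemma}\label{rational}
The fibre $\cN_c$ is generated by global sections, and $\cN|_{l_z}\cong\cO(1)^{n-2}\oplus\cO^{n-2}$ for all $z\in P(c).$ There is a holomorphic subbundle $\cL\subset P(c)\times\cN_c$ whose fibre at a real point consists of the Jacobi fields vanishing there. In a parallel frame along $\gamma_v,$ the operator $W_{\gamma_v'}$ is real-analytic.
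\end{lemma}

\begin{proof}
Any Jacobi field along $c$ comes from a variation of $v,$ which can be followed by a smooth variation of $E\in P.$ By Lemma \ref{planes} we get a variation of $\Sigma$ through totally geodesic immersions, and Lemma \ref{twistor} (iv) applies to the normal part of its variation field. So $\cN$ is generated at $c,$ and the summands of $\cN|_{l_z}$ have degree at least $0.$ Since $\cN^*\cong\cN(-1),$ half of them have degree $1$ and the others degree $0.$ Put $\cL_z=H^0(l_z,\cN(-1)),$ embedded in $\cN_c$ by evaluation.

Choose a local analytic frame $J_s$ of $\cL$ along the real points, written as a matrix solution in a parallel frame, and put $A(s)=J_s'(s).$ The Wronskian of $J_t$ and $J_s$ is $A(t)^TJ_s(t),$ and it is analytic in $(s,t).$ Its first three derivatives in $t$ at $s=t$ are $A^TA,$ $2A'^TA$ and $3A''^TA-A^T(1+W)A.$ The first two show that $A$ solves an analytic linear equation, and then the third shows that $W$ is analytic.
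\end{proof}

\section{Conjugate points and rigidity}

\subsection{The case $d=1$}

\begin{proposition}\label{sphere}
A Zoll manifold with $T=\pi,$ $K\geq 1$ and positive spherical rank has $d\geq 2.$
\end{proposition}

\begin{proof}
Choose $p$ such that the generic vectors are dense in $S_pM.$ By Lemma \ref{rational}, for these vectors $P_v$ is the space of solutions $E$ of
\[
\langle E,v\rangle=0,\qquad(\nabla^k_{v,\dots,v}W)(E,v)v=0\quad(k\geq 0).
\]
The coefficients are homogeneous polynomials in $v,$ so there is a non-zero homogeneous polynomial solution $E(v).$ Resolve the indeterminacy of the rational map $[v]\mapsto[E(v)]$ by real blow-ups \cite{Hi}. We obtain a closed $(n-1)$-manifold $X$ with smooth maps $[v],[E]:X\to P_pM,$ the first of which is birational. By continuity, $E\in P_v$ on all of $X.$

Let $\hat X\to X$ be the circle bundle whose fibre is the closed geodesic $\gamma_v.$ Define $\Psi:\hat X\to PM$ by parallel translation of the line $[E]$ along it. Let $\pi_1:PM\to M$ be the projection and $\pi_2([u])=\gamma_u(\pi/2).$ By Lemma \ref{degree}, $\pi_1\circ\Psi$ has odd degree. By Lemma \ref{planes}, $\pi_2\circ\Psi$ sends each circle to a single point, the pole of $\gamma_v$ in the plane of $(v,E).$ So it factors through $X$ and has degree zero modulo $2.$

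However, $\pi_2$ is the composition of $\pi_1$ with the diffeomorphism of $PM$ induced by $\phi_{\pi/2}.$ If $d=1,$ both maps pull $y$ back to the only non-zero element of $H^n(PM;\Z_2),$ which is a contradiction.
\end{proof}

\subsection{The case $d\geq 2$}

Let $v$ be generic, $r=\dim P_v$ and $k=\dim Q_v.$ By Lemma \ref{planes}, $k\leq a-1$ and $r\geq n-a\geq a.$ The bundle $\cL$ splits as $\cO(-1)^{r-1}\oplus\cL_Q,$ where $\cL_Q$ comes from the Jacobi fields with values in $Q.$ It is determined by its real points, so it does not depend on $E.$

\begin{lemma}\label{splitting}
$k=a-1$ and $\cL_Q\cong\cO(-2)^k.$
\end{lemma}

\begin{proof}
Write $\cL_Q^*=\bigoplus\cO(f_\mu)$ and $M_i=H^1({\mathbb P},\cN(-i)),$ for $i\geq 2.$ For every real $x\neq 0,$ multiplication $x:M_{i+1}\to M_i$ is injective, because $\cN(-i)$ has no sections on $l_x.$

If $x,x'$ are distinct real points of $P(c),$ then
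\begin{equation}\label{koszul}
xM_{i+1}\cap x'M_{i+1}=xx'M_{i+2}.
\end{equation}
To see this, use the Koszul sequence $0\to\cN(-i-2)\to\cN(-i-1)^2\to\cN(-i)\otimes{\mathcal I}_c\to 0.$ If $x\alpha=x'\beta,$ the class of $(\alpha,-\beta)$ in $H^1(\cN(-i)\otimes{\mathcal I}_c)$ comes from an element of $\cN_c,$ and it maps to zero in $H^2(\cN(-i-2))=H^0(\cN(i-2))^*.$ The composite map from $\cN_c$ to this space is the transpose of evaluation at $c,$ which is injective by Lemma \ref{rational}. So the class vanishes, and $(\alpha,-\beta)$ comes from $M_{i+2}.$

Blow up $c$ and project to $P(c).$ On the blow-up, $\cN(-2)$ is an extension of $\cL^*\otimes\cO_{\mathbb P}(-2)$ by $\cL\otimes\cO_{\mathbb P}(-1),$ and the latter has no cohomology on the fibres. The first direct image of $\cO_{\mathbb P}(-2)$ is a line bundle of degree $-1.$ Hence
\[
M_2=H^0(P(c),\cL^*(-1)),
\]
the value of a class at $z$ being its restriction to $l_z.$ In particular $zM_3$ consists of the sections vanishing at $z.$ Fix distinct real points $x_1,x_2,\dots$ of $P(c).$ By (\ref{koszul}) and induction, multiplication by $x_1\cdots x_{i-2}$ identifies $M_i,$ for $i\geq 3,$ with the space of sections of $\cL_Q^*(-1)$ vanishing at these points. Let $H_i$ be the real part of this space. It does not depend on $E,$ and $\dim H_i=\sum_\mu\max(f_\mu+2-i,0).$

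Regard the space $\R^3$ of $\Sigma$ as the subspace $\R^2\oplus\R E$ of $\R^2\oplus P_v,$ where $\R^2$ is the plane of $c.$ Each non-zero $x\in\R^2\oplus P_v$ lies in such a subspace, and multiplication by it gives an injective map $m_x:H_{i+1}\to H_i.$ For $x\in\R^2$ this is multiplication by the rational function $x/x_{i-1}$ on $P(c),$ whichever $E$ is used. The construction of Lemma \ref{twistor} can be made smoothly in $E,$ and the dimensions of the $M_i$ are constant, so these spaces and their multiplication maps vary continuously with $E.$ Thus $m_x$ is continuous and homogeneous of degree one in $x.$ It embeds $H_{i+1}\otimes\gamma^1$ in the trivial bundle $H_i$ over $\R P^{r+1},$ where $\gamma^1$ is the tautological line bundle.

We now argue as in the Hopf--Stiefel theorem on non-singular bilinear maps. Suppose that $i=\max f_\mu\geq 3.$ Then $1\leq b:=\dim H_{i+1}\leq k,$ and the quotient bundle has rank at most $k<a.$ Since $a$ is a power of $2,$ its total Stiefel--Whitney class is
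\[
(1+\omega)^{-b}=(1+\omega)^{a-b}(1+\omega^a)^{-1},\qquad\omega=w_1(\gamma^1).
\]
This contains $\omega^a,$ which is not zero because $a\leq r+1.$ This contradiction shows that all $f_\mu\leq 2.$

Finally, evaluation at $\gamma_v(0)$ defines a map $\cL_Q\to Q_v\otimes\C.$ Its determinant is a non-zero section of $\det\cL_Q^*.$ It vanishes at least $k$ times at $\gamma_v(0)$ and at least $a-1$ times at the conjugate points. So $k+a-1\leq\sum f_\mu\leq 2k,$ and the lemma follows from $k\leq a-1.$
\end{proof}

For any $v\in SM$ let $t_1\leq\dots\leq t_k$ be the conjugate times in $]0,\pi[,$ and let $\theta_v(t)$ be the volume density in polar coordinates along $\gamma_v.$ Put
\[
\eta(v)=-\sum_i\cot t_i .
\]
The $t_i$ are the zeros of $\theta_v,$ counted with their orders, and their number is constant. By the Malgrange preparation theorem, $\eta$ is smooth. Let $\delta(v)$ be the $k$-th elementary symmetric function of the eigenvalues of $W_v.$ It is a polynomial on each tangent space.

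\begin{lemma}\label{jacobi}
Along a generic geodesic there is an invertible $k\times k$ matrix $A(t)$ such that, in a parallel frame of $Q,$ the Jacobi fields in $Q$ vanishing at $s$ are spanned by the columns of
\begin{equation}\label{J}
J_s(t)=\sin(t-s)\bigl(\cos(t-s)A(t)-\sin(t-s)A'(t)\bigr).
\end{equation}
The matrix $A^TA$ is a quadratic form in $(\cos t,\sin t),$ and on $Q$
\begin{equation}\label{W}
\cJ A=\tfrac43WA,\qquad W'=-4WA'A^{-1}.
\end{equation}
Moreover, $\delta(\det A)^4$ is a positive constant and $\eta(\gamma_v')=(\log|\det A|)'.$ For all $v\in SM,$
\begin{equation}\label{density}
\theta_v(t)\exp\int_0^t\eta(\gamma_v')=\sin^{n-1}t\,\prod_i(\cos t-\cot t_i\sin t).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{splitting} there is a real frame $J_s$ which is a quadratic form in $(\cos s,\sin s).$ Since $J_t(t)=0,$ it has the form (\ref{J}), with $A$ invertible and some matrix $B$ in place of $A'.$ Then $J_s''(s)=0$ gives $B=A'.$ With $g=\sin^2(t-s)$ we have $2J_s=g'A-2gA'$ and
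\[
0=2\cJ J_s=g'\bigl(WA-3(A''+A)\bigr)-2g\bigl(A'''+A'+WA'\bigr).
\]
Both brackets vanish, which gives (\ref{W}). By the second equation, the kernel of the symmetric matrix $W$ is constant in $t,$ so it is zero by the definition of $Q.$ That equation also shows that $\delta=\det W|_Q$ is a constant multiple of $(\det A)^{-4}.$

The Wronskian of $J_t$ and $J_s$ is $A(t)^TJ_s(t)=-J_t(s)^TA(s).$ It is quadratic in each of $(\cos s,\sin s)$ and $(\cos t,\sin t),$ and divisible by $\sin(t-s).$ Dividing and putting $s=t,$ we see that $A^TA$ is quadratic. Putting $s=0,$
\[
\det\bigl(J_0(t)A(0)^{-1}\bigr)=\sin^kt\,\det\bigl(\cos t+\sin t\,A'(0)A(0)^{-1}\bigr)\frac{\det A(0)}{\det A(t)} .
\]
So the eigenvalues of $A'(0)A(0)^{-1}$ are the numbers $-\cot t_i.$ This gives the formula for $\eta,$ and (\ref{density}) for generic $v.$ The general case follows by continuity.
\end{proof}

\begin{lemma}\label{exact}
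There is a smooth function $\psi$ on $M$ with $\eta=d\psi.$
\end{lemma}

\begin{proof}
We first show that $\eta$ is a one-form. By Lemmas \ref{splitting} and \ref{jacobi}, the generic vectors are those with $\delta\neq 0.$ Let $X$ be the geodesic spray on $TM,$ and fix $p$ such that $\delta$ is not identically zero on $T_pM.$ Consider the formal series
\[
F=\sum_lX^l\delta\,\frac{t^l}{l!},\qquad H=\delta^{1/2}\sum_lX^l(\delta^{-1/2})\,\frac{t^l}{l!}=1+2\eta t+\cdots,\qquad FH^2=\delta .
\]
On $T_pM$ the coefficients of $F$ are polynomials and those of $H$ are rational functions. Along geodesics, $\delta^{-1/2}$ is a multiple of $\det A^TA,$ so it is killed by $X\prod_{i=1}^k(X^2+4i^2\|v\|^2).$ Hence the coefficients of $H$ have a common denominator. For an irreducible polynomial on $T_pM,$ let ${\rm ord}$ denote the least order to which it divides the coefficients of a series. By Gauss's lemma, ${\rm ord}\,F+2\,{\rm ord}\,H={\rm ord}\,\delta.$ The constant terms show that ${\rm ord}\,F\leq{\rm ord}\,\delta$ and ${\rm ord}\,H\leq 0.$ So ${\rm ord}\,H=0,$ and the homogeneous extension of $\eta$ is a polynomial of degree one. Such points $p$ are dense, so $\eta$ is a smooth one-form on $M.$

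By Lemma \ref{jacobi} and continuity, $\eta$ has zero integral on every closed geodesic. Hence $\eta=X\chi$ for a smooth function $\chi$ on $SM.$ Let $Y(v)\in v^\perp$ be the gradient of $\chi$ along the fibres of $SM.$ The commutation relations between $X$ and the vertical and horizontal gradients give, along every geodesic,
\[
\langle\cJ Y,\cdot\,\rangle=d\eta(\gamma',\cdot\,).
\]
On $S_pM$ the field dual to $d\eta(v,\cdot\,)$ is a Killing field, so it has no divergence. Therefore
\begin{equation}\label{zero}
\int_{SM}\langle\cJ Y,Y\rangle=0 .
\end{equation}

Let $v$ be generic. Apply Lemma \ref{twistor} to the plane of $(v,E),$ taking for $\varphi(u)$ the normal part of the vector dual to $d\eta(u,\cdot\,).$ By Lemma \ref{rational}, the extension $\tilde\cN$ splits on each line $l_z$ through $c.$ So the spaces $\tilde\cL_z=H^0(l_z,\tilde\cN(-1))$ form a subbundle of $P(c)\times\tilde\cN_c,$ with quotient $\cN_c/\cL=\cL^*.$ The normal part of $Y,$ with $\sigma=1,$ is an element of $\tilde\cN_c,$ and defines a holomorphic section of $\cL^*.$ At a real point, this section is the class of any Jacobi field having the same value as the normal part of $Y$ there.

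Pair this section with the frames of $\cL.$ The components of $Y$ in $P\cap E^\perp$ are then linear in $(\cos t,\sin t).$ As $E$ is arbitrary and $r\geq 2,$ the whole $P$-component of $Y$ is a Jacobi field. For the $Q$-component we find that $A^TY$ is quadratic in $(\cos t,\sin t).$ The fields in $Q$ with this property form a space of dimension $3k.$ It contains the $2k$-dimensional space of Jacobi fields and the fields $A\lambda,$ $\lambda\in\R^k,$ which are independent of them by (\ref{W}). So $Y$ is the sum of a Jacobi field and some $A\lambda,$ and
\[
\int_0^\pi\langle\cJ Y,Y\rangle\,dt=\frac43\int_0^\pi\langle WA\lambda,A\lambda\rangle\,dt\geq 0,
\]
with equality only for $\lambda=0.$ By (\ref{zero}), equality holds on all generic geodesics. Thus $d\eta=0,$ and $\eta$ is exact because $M$ is simply connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We pass to the universal covering, which is compact. The case $n=2$ is immediate and the case $n=3$ is proved in \cite{SSS}. Let $n\geq 4.$ By Proposition \ref{periodic}, (C) and Proposition \ref{zoll}, $M$ is Zoll and $T$ divides $2\pi.$ The Jacobi fields $\sin t\,E$ must vanish at $T,$ so $T=2\pi$ or $T=\pi.$

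Suppose that $T=2\pi.$ Since $K\geq 1,$ each geodesic has at least $n-1$ conjugate points in $]0,\pi]$ and, reversing it, at least $n-1$ in $[\pi,2\pi[.$ There are only $a-1\leq n-1$ in all, so they lie at $\pi.$ Then the index form on $[0,\pi]$ is non-negative. Evaluating it on the fields $\sin t\,Y,$ with $Y$ parallel, we get $W=0.$ This is case (i).

Suppose that $T=\pi.$ Then $d\geq 2$ by Proposition \ref{sphere}. Let $p$ be a minimum point of $\psi,$ so that $\sum\cot t_i=0$ for all $v\in S_pM.$ In particular $t_1\leq\pi/2.$ For $t<t_1,$ the product in (\ref{density}) is at most $\cos^{a-1}t,$ by the inequality of the arithmetic and geometric means. Since no geodesic minimizes beyond $t_1,$
\[
\vol M\leq\int_Me^{\psi-\psi(p)}\leq\int_{S_pM}\int_0^{t_1(v)}\sin^{n-1}t\,\cos^{a-1}t\,dt\,dv\leq V_0 .
\]
By Proposition \ref{volume}, equality holds throughout. So $\psi$ is constant, the argument applies at every point, and $t_1=\pi/2$ on $SM.$ As $\sum\cot t_i=0,$ all the $t_i$ equal $\pi/2.$ Thus $J_s(s+\pi/2)=0$ for all $s,$ and (\ref{J}) gives $A'=0.$ By (\ref{W}), $(\nabla_vR)(\cdot,v)v=0$ for generic $v,$ hence for all $v.$ This implies $\nabla R=0$ \cite[Ch.~2]{Be}. So $M$ is a simply connected symmetric space with $\min K=1$ and $d\geq 2,$ which is case (ii).
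\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The metric is Zoll by Proposition \ref{zoll}. By Lemma \ref{planes}, $\dim P_v\geq n-a>0$ for all $v,$ and Theorem \ref{main} applies.
\end{proof}

\end{document}
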